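\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cov}{Cov}

\title{Power-law decay for critical loop percolation in three dimensions}
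\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study percolation of random walk loops, allowing arbitrary changes to the short loops. In three dimensions and higher, we show that there is no infinite cluster at criticality. In three dimensions, we show that the critical probability of crossing an annulus of fixed shape stays away from zero and one at all large scales, and that the critical one-arm probability decays polynomially. Such bounds were known for the Gaussian free field on the metric graph, which is exactly solvable. Our proof needs no solvability. It applies to loop percolation on $\ZZ^3$ at its critical intensity, and to Bernoulli percolation on $\ZZ^3$ enhanced by loops of any positive intensity.
\end{abstract}

\section{Introduction}

\subsection{Loop percolation on lattices and metric graphs}

This paper concerns a family of percolation models built from random walk loops, among which are the sign clusters of the Gaussian free field on a metric graph. We first set up the definitions. Throughout, $d\ge3$.

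A \emph{loop} of length $n\ge2$ is a nearest-neighbor path $(x_0,\dots,x_n)$ in $\ZZ^d$ with $x_n=x_0$. We call $x_0$ its root and give it weight $n^{-1}(2d)^{-n}$. For finite $A\subset\ZZ^d$, let $\mu(A)$ be the total weight of the loops with range $A$. In \emph{loop percolation} with intensity $\alpha>0$, one samples a Poisson process of loops with $\alpha$ times this weight. Two vertices are connected if a finite chain of intersecting loops joins them. The critical intensity $\alpha_c$ for the existence of an infinite cluster lies in $[1/2,\infty)$; see \cite{LJL,Lupu,CS}. Its value is not known.

The same construction can be carried out with Brownian loops on the metric graph of $\ZZ^d$, whose traces on $\ZZ^d$ are the loops above. There the critical intensity is $1/2$, and the critical clusters are the sign clusters of the Gaussian free field \cite{Lupu,CDL}.

The following framework covers both settings and their short-range perturbations. Fix $q\ge1$, and let $\GG\subset\mathbb R^d$ be the graph obtained by cutting each edge of $\ZZ^d$ into $q$ equal pieces. (The reader may take $\GG=\ZZ^d$ on a first reading.) A \emph{link} is a finite connected set $S$ of at least two vertices of $\GG$. Its \emph{trace} is $S\cap\ZZ^d$. Given a function $\lambda\ge0$ on links, we declare each link $S$ open with probability $1-e^{-\lambda(S)}$, independently. We write $A\lr A'$ if $A$ and $A'$ intersect or are joined by a finite chain of intersecting open links. Let $\theta(\lambda)$ be the probability that the cluster of the origin is infinite.

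Let $B_r(x)$ be the $\ell_\infty$-ball of radius $r$ in $\GG$ around $x\in\ZZ^d$, and let $\partial B_r(x)$ be the set of points of $\ZZ^d$ at $\ell_\infty$-distance $r$ from $x$. We omit $x$ when it is the origin. Fix $D\ge0$. We say that $\lambda$ is \emph{of loop type} if it is invariant under the symmetries of $\ZZ^d$, if $\|\lambda\|:=\sum_{S\cap B_1\ne\emptyset}|\lambda(S)|$ is finite, and if for some $\alpha=\alpha(\lambda)>0$,
\begin{equation}\label{eq-type}
\sum_{S:\,S\cap\ZZ^d=A}\lambda(S)=\alpha\mu(A)\qquad\text{whenever }\diam A>D .
\end{equation}
For $q=1$, the choice $\lambda=\alpha\mu$ is loop percolation. One may also add Bernoulli bond percolation to it, or delete all the short loops.

\subsection{Main results}

The first result says that the phase transition is continuous.

\begin{theorem}\label{thm-cont}
Let $d\ge3$. Among intensities of loop type, the set $\{\lambda:\theta(\lambda)>0\}$ is open for the norm $\|\cdot\|$. In particular, loop percolation on $\ZZ^d$ has no infinite cluster at $\alpha_c$.
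\end{theorem}

The main result of the paper is a quantitative version in three dimensions. It holds throughout the non-percolating region, which by Theorem~\ref{thm-cont} includes the critical points.

\begin{theorem}\label{thm-power}
Let $d=3$ and $0<\alpha_0<\alpha_1$. There exist $c,C,\eta>0$, depending only on $D,\alpha_0,\alpha_1$, with the following property. If $\lambda$ is of loop type, $\alpha(\lambda)\in[\alpha_0,\alpha_1]$ and $\theta(\lambda)=0$, then
\begin{align}
c\,\frac nN\le\PP(B_n\lr\partial B_N)&\le C\Big(\frac nN\Big)^{\eta},&&1\le n\le N,\label{eq-power}\\
c\le\PP(B_n\lr\partial B_{2n})&\le1-c,&&n\ge C.\label{eq-rsw}
\end{align}
\end{theorem}

The content of the theorem lies in the upper bounds; a single loop gives the lower bounds. We record two consequences. The first concerns the integer lattice.

\begin{corollary}\label{cor-lattice}
Consider loop percolation on $\ZZ^3$, and let $\cC(0)$ be the cluster of the origin. There exist $C,\eta>0$ such that at $\alpha=\alpha_c$, for all $N\geq1$,
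\[
\PP(0\lr\partial B_N)\le CN^{-\eta},\qquad \PP(|\cC(0)|\ge N)\le CN^{-\eta/3}.
\]
Moreover, $\theta(\alpha\mu)\le C(\alpha-\alpha_c)^{\eta/(3+\eta)}$ for all $\alpha>\alpha_c$.
\end{corollary}

The second concerns a family that interpolates between the Gaussian free field, at $(\alpha,p)=(1/2,0)$, and Bernoulli percolation, at $\alpha=0$.

\begin{corollary}\label{cor-metric}
On the metric graph of $\ZZ^3$, superpose the loops of intensity $\alpha$ and Bernoulli bond percolation with parameter $p$. The set of $(\alpha,p)\in(0,\infty)\times[0,1)$ for which there is an unbounded cluster is relatively open. At every other $(\alpha,p)\in(0,\infty)\times[0,1)$, the bounds \eqref{eq-power} and \eqref{eq-rsw} hold, with constants depending only on $\alpha$.
\end{corollary}

\begin{remark}
Our constants degenerate as $\alpha\to0$, so we obtain nothing for Bernoulli percolation itself. Nor do we reach the level sets of the discrete Gaussian free field, for which we know of no representation by independent links.
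\end{remark}

\subsection{Related work}

Ding and Wirth \cite{DW} used an exploration martingale to show that the critical one-arm probability for the Gaussian free field on the metric graph of $\ZZ^3$ is $N^{-1/2+o(1)}$. They pointed out that their method is hard to transfer to the integer lattice. The exact order, and the analogue of \eqref{eq-power} with exponent $1/2$, were obtained in \cite{DPR,CD24}. The scaling limit was recently constructed in \cite{CD26}. These works rely on identities that hold at the solvable point $\alpha=1/2$ on the metric graph. Theorem~\ref{thm-power} does not identify an exponent, but it shows that polynomial decay does not depend on these identities.

Loop percolation on $\ZZ^d$ was introduced in \cite{LJL}. Chang and Sapozhnikov \cite{CS} proved polynomial upper bounds for intensities below an auxiliary threshold, defined by crossing probabilities staying away from one. Theorem~\ref{thm-power} shows that for $d=3$ such bounds hold up to and including $\alpha_c$. The supercritical phase was studied in \cite{Chang}.

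For Bernoulli percolation, Kozma and Nitzan \cite{KN} reduced the absence of percolation at criticality to a conjectured inequality. Such an inequality, for independent hyperedges, was recently proved in \cite{OAI}, where it is used to settle the problem on $\ZZ^3$. We rely on it (Proposition~\ref{prop-KN}). Our proof of Theorem~\ref{thm-cont} adapts the renormalization of Kozma and Nitzan, which in turn builds on Grimmett and Marstrand \cite{GM}. In that scheme a cluster is extended from a \emph{seed}, a fully open box. Seeds of size $m$ are exponentially rare, so the scheme compares very distant scales and does not give a power law.

The new ingredient in Theorem~\ref{thm-power} is that in three dimensions a single loop, at a fixed fraction of the macroscopic scale, can serve as a seed. This leads to a criterion for percolation that involves one annulus of \emph{bounded} aspect ratio (Proposition~\ref{prop-ratio}). The obstacle is that a path of diameter $r$ may have capacity as small as $r/\log r$, in which case loops of size $r$ rarely meet it. We remove the logarithm by showing that a cluster is thickened by the loops it collects on smaller scales (Lemma~\ref{lem-thick}). The observation that attached loops raise the capacity of a cluster in three dimensions appears, for another purpose, in \cite{CS}.

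Finally, we compare with long-range percolation with connection probabilities $|x-y|^{-s}$. Power-law bounds at criticality were proved by Hutchcroft \cite{Hut} for $d<s<2d$. Loops correspond to the marginal case $s=2d$, since the expected number of them that cross an annulus of fixed shape is of order one. In one dimension the marginal case has a discontinuous transition \cite{AN}. For Bernoulli percolation, bounds like \eqref{eq-rsw} are the hypothesis from which hyperscaling is derived in \cite{BCKS}; we are not aware of a proof of them on $\ZZ^3$.

\subsection{Discussions on future directions}

\begin{itemize}
\item It would be very interesting to prove Theorem~\ref{thm-power} for level sets of the discrete Gaussian free field on $\ZZ^3$.
\item The exponent $\eta$ is not explicit. A lower bound on $\eta$ that is uniform as $\alpha\to0$, with uniform $C$, would give polynomial decay for critical Bernoulli percolation on $\ZZ^3$.
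\item One expects \eqref{eq-rsw} also for $d=4,5$. In those dimensions a path is too thin to collect enough loops, and Lemma~\ref{lem-thick} would need a substitute.
\end{itemize}

\subsection{Notation conventions and organization}

Distances and diameters are taken in the $\ell_\infty$-norm, written $|\cdot|$. We write $\cC(O)$ for the union of the clusters of the points of $O$, and ``$A\lr A'$ in $U$'' if the connection can be made with links contained in $U$. We assume throughout that $\lambda$ is of loop type with $\alpha(\lambda)\in[\alpha_0,\alpha_1]$. The constants $c,C>0$ may change from line to line and depend only on $d,D,\alpha_0,\alpha_1$. In particular, they do not depend on $q$ or on the short links. Note that the trace of a cluster is connected in $\ZZ^d$, and that a link with non-empty trace lies within distance one of its trace.

We use standard estimates for simple random walk \cite{LL}, and the following bound from \cite[Section 2]{CS}: for $N\ge2n$,
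\begin{equation}\label{eq-loops}
\sum\{\mu(A):A\text{ meets }B_n\text{ and }\partial B_N\}\le C(n/N)^{d-2}.
\end{equation}

Section~\ref{sec-ineq} contains the connection inequality and two consequences of independence. In Section~\ref{sec-high} we give a finite-size criterion for percolation and prove Theorem~\ref{thm-cont}. In Section~\ref{sec-3d} we prove Theorem~\ref{thm-power} and its corollaries.

\section{Connection inequality}\label{sec-ineq}

A \emph{system} is a finite family of links that are open independently, with arbitrary probabilities in $[0,1]$. It is \emph{admissible in $U$} if every link $S\subset U$ is open with probability at least $1-e^{-\lambda(S)}$. Systems arise when we condition on the states of some links and discard others.

\begin{proposition}\label{prop-KN}
In any system, for a vertex $o$ and non-empty finite sets $A,T$,
\[
\PP(o\lr A,\ o\nlr T)\le\max_{a\in A}\PP(a\nlr T).
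\]
\end{proposition}

This is a form of the inequality conjectured in \cite{KN} and established in \cite{OAI}. We claim no originality for the statement or for the method of proof. So that the reader can check the exact form we use, a proof is given at the end of this section. We apply it through the next lemma.

\begin{lemma}\label{lem-ext}
For every $\eps>0$ there is $\delta(\eps)>0$ such that the following holds in any system. If $\cK$ is a family of links with $\PP(S\lr T)\ge1-\delta(\eps)$ for all $S\in\cK$, then
\[
\PP\big(\cC(o)\text{ meets an open link of }\cK,\ o\nlr T\big)\le\eps/2 .
\]
\end{lemma}

\begin{proof}
Write $\delta=\delta(\eps)$, and let $\xi$ record the states of the links of $\cK$. Call $S\in\cK$ \emph{bad} if $\PP(S\nlr T\mid\xi)>\sqrt\delta$. The event $\{S\lr T\}$ does not depend on the state of $S$, so Markov's inequality gives
\begin{equation}\label{eq-bad}
\PP(S\text{ is open and bad})\le\sqrt\delta\,\PP(S\text{ is open}).
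\end{equation}
Let $A$ be the union of the open links of $\cK$ that are not bad. Applying Proposition~\ref{prop-KN} conditionally on $\xi$, we get $\PP(o\lr A,\,o\nlr T)\le\sqrt\delta$.

Let $\cC^-$ be the cluster of $o$ formed without the links of $\cK$. It is independent of $\xi$. If $\cC(o)$ meets an open link of $\cK$, then so does $\cC^-$. Fix $k\ge1$, condition on $\cC^-$, and consider the links of $\cK$ that meet it. If their probabilities of being open sum to at most $k+1$, select all of them. Otherwise, select a subfamily whose probabilities sum to a number in $[k,k+1]$; the chance that none of these is open is at most $e^{-k}$. In both cases, by \eqref{eq-bad}, the chance that some selected link is open and bad is at most $(k+1)\sqrt\delta$. Hence the probability that $\cC(o)$ meets an open link of $\cK$ while $o\nlr A$ is at most $e^{-k}+(k+1)\sqrt\delta$. Choose $k$ large, and then $\delta$ small.
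\end{proof}

For a family $\cK$ of links and a set $A$, let $\lambda_\cK(A)$ be the sum of $\lambda(S)$ over the links $S\in\cK$ that meet $A$.

\begin{lemma}\label{lem-avoid}
Consider a system admissible in $U$, and a family $\cK$ of links contained in $U$. For any set $O$ and any $a>0$,
\[
\PP\big(\lambda_\cK(\cC(O))\ge a,\ \cC(O)\text{ meets no open link of }\cK\big)\le e^{-a}.
\]
\end{lemma}

\begin{proof}
On this event $\cC(O)$ equals the set $\cC^-$ formed without the links of $\cK$. Condition on $\cC^-$, which is independent of those links.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-KN}]
We may assume that $o\notin A$ and, by continuity, that no link is open with probability one. Label $o$ by $0$ and the points of $A$ by $1,\dots,n$. Let $\cC_i$ be the cluster of $i$. For $0\le k\le n$, put $A_k=\{k+1,\dots,n\}$ and $p_k=\PP(k\nlr A_k)>0$. Write $\E_k$ and $\cov_k$ for expectation and covariance given $\{k\nlr A_k\}$. Let $F$ be an increasing function on the vertex sets that contain $k$ and avoid $A_k$. Define vectors indexed by $i\in\{0,\dots,n\}$ by
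\[
h_k(i)=\E_k[\one_{i\in\cC_k}],\qquad c_k^F(i)=\cov_k\big(F(\cC_k),\one_{i\in\cC_k}\big).
\]
We have $h_k(k)=1$ and $h_k(i)=0$ for $i>k$. So $h_0,\dots,h_n$ is a basis, and $h_0$ is the indicator of $0$. Moreover,
\begin{equation}\label{eq-label}
\E[F(\cC_i);\ \text{the largest label in }\cC_i\text{ is }k]=p_k\big(\E_k[F(\cC_k)]\,h_k(i)+c_k^F(i)\big).
\end{equation}

\emph{We claim that $c_k^F$ lies in the cone $\Gamma_k$ generated by $h_0,\dots,h_{k-1}$.} The proof is by induction on $k$; note that $c_0^F=0$. Let $k\ge1$. By the induction hypothesis and \eqref{eq-label}, if $H\ge0$ is an increasing function on the sets that avoid $\{k,\dots,n\}$, then
\begin{equation}\label{eq-cone}
\big(\E[H(\cC_i);\ i\nlr\{k,\dots,n\}]\big)_{i}\in\Gamma_k .
\end{equation}

We use the resampling chain of \cite{BHK}. Let $\mathcal D=\cC(A_k)$. A superscript $\setminus Z$ will mean that a cluster is formed using only the links disjoint from $Z$. Given that a union of clusters equals $Z$, the links disjoint from $Z$ keep their original law. Put
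\[
\Phi(Z)=\E[F(\cC_k^{\setminus Z})],\qquad (QF)(Y)=\E[\Phi(\mathcal D^{\setminus Y})].
\]
Thus $\Phi(\mathcal D)=\E_k[F(\cC_k)\mid\mathcal D]$ and $QF(\cC_k)=\E_k[\Phi(\mathcal D)\mid\cC_k]$. The function $\Phi$ is decreasing, so $QF$ is increasing. Also
\[
c_k^F=r^F+c_k^{QF},\qquad\text{where } r^F(i)=\E_k\big[(F(\cC_k)-\Phi(\mathcal D))\one_{i\in\cC_k}\big].
\]
Whatever $Y$ is, we have $\mathcal D^{\setminus Y}=A_k$ with probability bounded below. So $Q$ contracts oscillations strictly, and $c_k^{Q^mF}\to0$. Since $\Gamma_k$ is closed, it suffices to show that $r^F\in\Gamma_k$ for every increasing $F$.

The variable $F(\cC_k)-\Phi(\mathcal D)$ has conditional mean zero given $\mathcal D$. Hence
\[
r^F(i)=\E_k\big[(\Phi(\mathcal D)-F(\cC_k))\one_{i\notin\cC_k\cup\mathcal D}\big]=p_k^{-1}\,\E[H(\cC_i);\ i\nlr\{k,\dots,n\}].
\]
Here we conditioned on $\cC_i=Y$, and, writing $Z=\mathcal D^{\setminus Y}$,
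\[
H(Y)=\E\big[\one_{k\notin Z}\big(\Phi(Z)-F(\cC_k^{\setminus Y})\big)\big]=\E\big[\one_{k\notin Z}\big(F(\cC_k^{\setminus Z})-F(\cC_k^{\setminus Y})\big)\big].
\]
The second equality holds because the value of $Z$ is determined by the links that meet it. If $k\notin Z$, then $\cC_k^{\setminus Y}$ is disjoint from $Z$, and so is contained in $\cC_k^{\setminus Z}$. The last integrand is therefore non-negative. When $Y$ increases, both $Z$ and $\cC_k^{\setminus Y}$ decrease, so the integrand increases. By \eqref{eq-cone}, the claim follows.

Now let $F$ be any increasing function of vertex sets, and put $x^F(i)=\E[F(\cC_i);\,i\lr A]$. Sum \eqref{eq-label} over $k\ge1$. By the claim, the $h_0$-coordinate of $x^F$ in our basis is non-negative, and it vanishes if $F$ is constant. The $h_0$-coordinate of a vector $x$ has the form $x(0)-\sum_{a\in A}b_ax(a)$, with fixed real numbers $b_a$. Thus
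\[
\E[F(\cC_0);\,o\lr A]\ge\sum_{a\in A}b_a\,\E[F(\cC_a)],\qquad \sum_{a\in A}b_a=\PP(o\lr A).
\]
Taking $F(Y)=-\one\{Y\cap A\subset\{a\}\}$ gives $0\ge-b_a\PP(a\nlr A\setminus\{a\})$, so $b_a\ge0$. Taking $F(Y)=-\one\{Y\cap T=\emptyset\}$ then proves the proposition.
\end{proof}

\section{Percolation in three and higher dimensions}\label{sec-high}

Fix a scale $N$, and let $w=\lfloor N/(8d)\rfloor$. A \emph{facet} of $B_N(v)$ is one of the $d2^d$ images of $v+\{N\}\times\{0,\dots,N\}^{d-1}$ under the lattice symmetries that fix $v$. We call $A\subset\ZZ^d$ an \emph{$(N,\delta)$-seed} if there is $v\in A$ such that
\[
\PP\big(A\lr F\text{ in }B_{2N}(v)\big)\ge1-\delta\qquad\text{for every facet $F$ of $B_N(v)$.}
\]
A link is an $(N,\delta)$-seed if its trace is one. A \emph{rectangle} is the set of points of $\GG$ in a product of intervals with integer endpoints and lengths at most $20N$. Its closed $w$-neighborhood is denoted by $\Lambda^w$.

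We say that $N$ is \emph{$\eps$-good} if $w\ge1$ and, for every rectangle $\Lambda$, every system admissible in $\Lambda^w$ and every vertex $o\notin\Lambda^w$,
\begin{equation}\label{eq-good}
\PP\big(o\lr\Lambda,\ \cC(o)\text{ meets no open $(N,\delta(\eps))$-seed contained in }\Lambda^w\big)\le\eps/2 .
\end{equation}
Both of our theorems follow from the criterion below, whose proof is deferred to Section~\ref{sec-renorm}.

\begin{proposition}\label{prop-crit}
There is $\eps_*=\eps_*(d)>0$ such that if some scale is $\eps_*$-good, then $\theta(\lambda)>0$.
\end{proposition}

Seeds are produced with the help of the square-root trick.

\begin{lemma}\label{lem-facet}
Let $N>D$ and $N\geq m\ge1$, and suppose that $\PP(B_m\lr\partial B_N)\ge1-\delta_1$. Then for every facet $F$ of $B_N$,
\[
\PP(B_m\lr F\text{ in }B_{2N})\ge1-(C\delta_1)^{1/(d2^d)}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq-loops}, with probability at least $c$ no open link meets both $B_N$ and the complement of $B_{2N}$. This event is independent of the links contained in $B_{2N}$. On it, a connection from $B_m$ to $\partial B_N$ can be made in $B_{2N}$. So the probability that there is no such connection in $B_{2N}$ is at most $\delta_1/c$. The facets cover $\partial B_N$, and the result follows from Harris' inequality and symmetry.
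\end{proof}

\subsection{Proof of Theorem~\ref{thm-cont}}

Suppose that $\theta(\lambda)>0$, and take $\alpha_0<\alpha(\lambda)<\alpha_1$. Choose $\delta_1$ so that the error in Lemma~\ref{lem-facet} is at most $\delta(\eps_*)$. By ergodicity, there is $m>D$ such that $B_m$ meets an infinite cluster with probability greater than $1-\delta_1$. Let $b=\mu(B_m\cap\ZZ^d)>0$, and choose $N$ so large that $w\ge2m+2$ and $e^{-\alpha_0bw/4}\le\eps_*/2$.

The links that meet $B_N$ have finite total intensity. So the inequalities $\PP(B_m\lr\partial B_N)>1-\delta_1$ and $\alpha_0<\alpha<\alpha_1$ remain true for all $\lambda'$ of loop type close to $\lambda$. For such $\lambda'$, Lemma~\ref{lem-facet} shows that each set $B_m(v)\cap\ZZ^d$ is an $(N,\delta(\eps_*))$-seed.

Suppose now that $o\notin\Lambda^w$ and $o\lr\Lambda$. Then $\cC(o)$ contains at least $w/4$ lattice points $v$ within distance $w/2$ of $\Lambda$. The links with trace $B_m(v)\cap\ZZ^d$, for these $v$, are contained in $\Lambda^w$, meet $\cC(o)$, and have total intensity at least $\alpha_0bw/4$. By Lemma~\ref{lem-avoid}, the scale $N$ is $\eps_*$-good for $\lambda'$. Proposition~\ref{prop-crit} gives $\theta(\lambda')>0$. \qed

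\subsection{Proof of Proposition~\ref{prop-crit}}\label{sec-renorm}

We first show that a cluster can be steered at a small cost in probability.

\begin{lemma}\label{lem-move}
Let $N$ be $\eps$-good, let $a\in\{2,8\}$, and let $x,y\in\ZZ^d$ satisfy $|x-y|\le N$. If a system is admissible in $B_{(a+6)N}(x)$ and $o$ lies outside this box, then
\[
\PP(o\lr B_{2N}(y))\ge\PP(o\lr B_{aN}(x))-8d\eps .
\]
\end{lemma}

\begin{proof}
Let $\Lambda$ be a rectangle centered at $y$, with half-widths $\ell_1,\dots,\ell_d\in[N,(a+2)N]$. Fix a direction $i$. Let $\Lambda'$ be centered at $y$, with half-widths $\ell_i'=\max(\ell_i+w-N,N)$ and $\ell_j'=\ell_j+w$ for $j\ne i$. For a lattice point $v\in\Lambda^w$, consider the facet of $B_N(v)$ perpendicular to direction $i$ whose signs all point from $v$ towards $y$. It is contained in $\Lambda'$. Also $B_{2N}(v)\subset B_{(a+6)N}(x)$. Hence every seed contained in $\Lambda^w$ is connected to $\Lambda'$ with probability at least $1-\delta(\eps)$. By \eqref{eq-good} and Lemma~\ref{lem-ext},
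\[
\PP(o\lr\Lambda')\ge\PP(o\lr\Lambda)-\eps.
\]
Start from $B_{(a+1)N}(y)\supset B_{aN}(x)$, and apply this step $a$ times in each direction. Since $adw\le N$, the half-widths never exceed $(a+2)N$, and at the end they are at most $2N$.
\end{proof}

Choose $\eps_0>0$ so that site percolation on $\ZZ^2$ with parameter $1-9\eps_0$ is supercritical. Put
\[
J=\lceil2/\eps_0^2\rceil,\qquad K=200(J+1),\qquad\eps_*=\eps_0/(16dK),
\]
and let $N$ be $\eps_*$-good. We explore the coarse lattice $KN\ZZ^2\times\{0\}^{d-2}$.

For a directed coarse edge $e=(z,z')$, let $x_i=z+\frac iK(z'-z)$ for $0\le i\le K$. The \emph{tube} of $e$ is the union of the boxes $B_{14N}(x_i)$. Let $\cW_e$ be the family of links contained in one of these boxes, and let $\cN_e\subset\cW_e$ be the family of links contained in one of the boxes $B_{8N}(x_i)$. The tubes of two distinct undirected edges are disjoint, unless the edges share an endpoint $z$, in which case they meet only inside $B_{14N}(z)$.

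Let $z_1$ be a coarse neighbor of the origin. We add to the configuration, as an open link, the segment from $0$ to $z_1$. It suffices to show that the origin is then in an infinite cluster with positive probability, because adding one link merges only finitely many clusters.

At any stage of the exploration, let $\omega$ consist of this segment and the links revealed to be open. Call an edge $e=(z,z')$ \emph{promising} if, given what has been revealed, the probability that $0\lr B_{2N}(z')$ using $\omega$ and the open links of $\cW_e$ is at least $1-\eps_0$. Initially the edge $(0,z_1)$ is promising, and only the origin counts as examined. We examine $z_1$ first, with parent $0$. After that, as long as possible, we examine a new vertex whose parent is a neighboring \emph{successful} vertex (defined below). We maintain two properties.
\begin{enumerate}
\item[(I)] Every revealed link lies either in the tube of an edge with both endpoints examined, or in the first half of the tube of an edge with examined tail.
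\item[(II)] Every edge from a successful vertex to an unexamined vertex is promising.
\end{enumerate}

\emph{Examining a vertex.} Let $z$ be the new vertex and $z^-$ its parent. Probabilities are now conditional on the past. Let $e=(z,z')$ be an edge leading to an unexamined vertex. By (I), no link contained in the tube of $e$ has been revealed. Consider the system formed by $\omega$ and the unrevealed links of $\cW_{(z^-,z)}\cup\cN_e$. It is admissible in each $B_{8N}(x_i)$. Since $(z^-,z)$ is promising, $K$ applications of Lemma~\ref{lem-move} with $a=2$ show that in this system
\[
\PP(0\lr B_{2N}(z'))\ge1-\eps_0-8dK\eps_*=1-\tfrac32\eps_0 .
\]
For $1\le j\le J+1$, let $\Sigma_j$ be the set of lattice points of $B_{8N}(x_{50j})$ in the hyperplane through $x_{50j}$ perpendicular to $e$. Let $E_j$ be the event that $0\lr\Sigma_j$ in this system. The part of the tube beyond $\Sigma_j$ can be reached only through $\Sigma_j$. Hence
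\[
E_1\supset\dots\supset E_{J+1}\supset\{0\lr B_{2N}(z')\},
\]
and we can choose $j=j(e)\le J$, as a function of the past, with $\PP(E_j\setminus E_{j+1})\le1/J$.

We now reveal $\cW_{(z^-,z)}$. For each $e$ as above, we also reveal the links contained in some $B_{8N}(x_i)$ with $i\le50j(e)+8$. This preserves (I). We call $z$ \emph{successful} if, after this, $0\lr B_{2N}(z)$ using $\omega$, and all these edges $e$ are promising.

\emph{The probability of success.} Fix $e$, and write $j=j(e)$. The revealed links determine $E_j$, as one sees by stopping a connection at its first visit to $\Sigma_j$. Let $X$ be the conditional probability of $E_{j+1}$ given the revealed links. Then $\E[1-X;E_j]\le1/J$, and so
\[
\PP(X<1-\eps_0/2)\le\PP(E_j^c)+\frac2{J\eps_0}\le\tfrac52\eps_0 .
\]
The revealed links extend at most $(50j+16)N$ along $e$. So no link contained in a box $B_{14N}(x_i)$ with $i\ge50(j+1)$ has been revealed. In the system that uses all of $\cW_e$, apply Lemma~\ref{lem-move} once with $a=8$, starting from $B_{8N}(x_{50(j+1)})\supset\Sigma_{j+1}$, and then repeatedly with $a=2$. The conditional probability that $0\lr B_{2N}(z')$ is thus at least $X-\eps_0/2$. Therefore $e$ is promising except with probability $\frac52\eps_0$. There are at most three such edges, and $(z^-,z)$ was promising. So $z$ is successful with probability at least $1-9\eps_0$.

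Property (II) persists. Indeed, suppose $z$ is successful and $z'$ is still unexamined. A link of $\cW_{(z,z')}$ that is due to be revealed at a later step must lie in $B_{14N}(z)$, and all such links were revealed when $z$ was examined.

By \cite[Lemma 1]{GM}, the set of successful vertices stochastically dominates the cluster of $z_1$ in site percolation with parameter $1-9\eps_0$ on the coarse lattice minus the origin. It is therefore infinite with positive probability, and then so is the cluster of the origin. \qed

\section{Crossing probabilities in three dimensions}\label{sec-3d}

From now on $d=3$. We will deduce Theorem~\ref{thm-power} from the following criterion. Its point is that $L$ and $\delta_1$ do not depend on $m$.

\begin{proposition}\label{prop-ratio}
There exist an integer $L\ge2$ and $\delta_1\in(0,1/2)$, depending only on $D,\alpha_0,\alpha_1$, such that if $\PP(B_m\lr\partial B_{Lm})>1-\delta_1$ for some $m\ge1$, then $\theta(\lambda)>0$.
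\end{proposition}

The proof uses three lemmas, which are established in the subsections below. Let $G(x,y)\le C/(1+|x-y|)$ be the Green's function of simple random walk $(X_n)$ on $\ZZ^3$. Let $\capa(A)$ be the capacity of $A\cap\ZZ^3$. For a constant $c_1>0$ and an integer $t$, let $\cL_t$ be the set of loops that have length in $[t^2,2t^2]$, stay within distance $t$ of their root, and have a range of capacity at least $c_1t$. The first lemma is a routine random walk estimate.

\begin{lemma}\label{lem-hit}
One can choose $c_1$ and $t_0$ so that the following hold for all $t\ge t_0$ and all finite $A\subset\ZZ^3$.
\begin{enumerate}
\item[(a)] The loops of $\cL_t$ that meet $A$ have total weight at least $c\capa(A)/t$.
\item[(b)] The loops of $\cL_t$ that are rooted at $v$ and avoid $A$ have total weight at most $Ct^{-3}\,P_v(X_n\notin A\text{ for all }n\le t^2/2)$.
\end{enumerate}
\end{lemma}

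Since $\capa(A)\le C(1+\diam A)$, the loops of $\cL_t$ have diameter at least $ct$. We enlarge $t_0$ so that this exceeds $D$, which lets us apply \eqref{eq-type} to their ranges.

The second lemma is the key estimate. Let $\pi$ be a $1$-Lipschitz function on $\GG$ that is integer-valued on $\ZZ^3$. For a finite interval $I$ of integers, the \emph{layer} of $I$ is the set $\{y\in\GG:\min I\le\pi(y)\le\max I\}$. Given a set $\cC$, let $\cC_I$ be the set of lattice points of $\cC$ in this layer. We say that $\cC$ \emph{spans} $I$ if $\pi(\cC_I)=I$.

\begin{lemma}\label{lem-thick}
There is a function $f$, depending only on $D$ and $\alpha_0$, with $f(x)\to0$ as $x\downarrow0$, such that the following holds. For any $\pi$, any $I$, any system admissible in the layer of $I$, and any finite set $O$, the set $\cC=\cC(O)$ satisfies
\[
\PP\big(\cC\text{ spans }I,\ \capa(\cC_I)\le x|I|\big)\le f(x).
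\]
\end{lemma}

The third lemma says that most macroscopic loops are seeds.

\begin{lemma}\label{lem-seeds}
Given $M\ge1$ and $\delta,\zeta>0$, there exist $L_0$ and $\delta_1>0$ with the following property. Suppose that $L\geq L_0$ and $\PP(B_m\lr\partial B_{Lm})>1-\delta_1$. Put $N=Lm$ and $r=\lfloor N/M\rfloor$. Then for each $v$, the loops of $\cL_r$ that are rooted at $v$ and whose range is not an $(N,\delta)$-seed have total weight at most $\zeta r^{-3}$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop-ratio}]
We show that $N=Lm$ is $\eps_*$-good. Put $\delta=\delta(\eps_*)$. Choose $k$ and $\kappa>0$ with $e^{-k}\le\eps_*/4$ and $f(\kappa)\le\eps_*/4$. Let $r=\lfloor N/M\rfloor$, where $M$ is a large constant. We will take $L$ large enough that $r\ge t_0$.

Let $\Lambda$, $o$ and the system be as in \eqref{eq-good}, and write $\cC=\cC(o)$. Take $\pi=\dist(\cdot,\Lambda)$, and let $I$ be the set of integers in $[w/4,w/2]$. If $o\lr\Lambda$, then $\cC$ spans $I$. By Lemma~\ref{lem-thick} we may then assume, at a cost of $\eps_*/4$ in probability, that $\capa(\cC_I)>\kappa|I|\geq c\kappa N$.

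By Lemma~\ref{lem-hit}(a), the loops of $\cL_r$ that meet $\cC_I$ have weight at least $c\kappa M$. Fix $M$ so that this is at least $1+k/\alpha_0$, and so that $3r\le w/2$. The links whose traces are the ranges of these loops are then contained in $\Lambda^w$. The roots of these loops lie in $\Lambda^w$, which has at most $CM^3r^3$ lattice points. Apply Lemma~\ref{lem-seeds} with $\zeta=1/(CM^3)$; this determines $L$ and $\delta_1$. Among our loops, those that do not give seeds have weight at most one.

Thus the family $\cK$ of seeds contained in $\Lambda^w$ satisfies $\lambda_\cK(\cC)\ge k$. By Lemma~\ref{lem-avoid}, the probability that this holds while $\cC$ meets no open link of $\cK$ is at most $\eps_*/4$. This proves \eqref{eq-good}, and Proposition~\ref{prop-crit} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-power}]
For the lower bounds, take $t=CN$ so large that the loops of $\cL_t$ have diameter greater than $2N$. By Lemma~\ref{lem-hit}(a), those that meet $B_n$ have weight at least $cn/N$, and any one of them joins $B_n$ to $\partial B_N$.

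Now let $\theta(\lambda)=0$. By Proposition~\ref{prop-ratio},
\begin{equation}\label{eq-block}
\PP(B_m\nlr\partial B_{Lm})\ge\delta_1\qquad\text{for all }m\ge1 .
\end{equation}
For $n\ge L$, put $m=\lfloor n/L\rfloor$ and cover $\partial B_n$ by $CL^2$ boxes $B_m(x)$ with $x\in\partial B_n$. If none of these is connected to the corresponding $\partial B_{Lm}(x)$, then $B_n\nlr\partial B_{2n}$. Harris' inequality and \eqref{eq-block} give \eqref{eq-rsw}.

For \eqref{eq-power}, let $R\ge2L+D+1$ be a large integer. Put $m_j=nR^j$ and $U_j=\{y\in\GG:m_j\le|y|\le Lm_j\}$ for $0\le j<J$, where $J$ is the number of $j\ge0$ with $Lm_j\le N$. Call a link \emph{long} if it meets at least two of these annuli. Let $Y$ be the number of annuli met by an open long link.

If $B_n\lr\partial B_N$, then each $U_j$ is crossed by a chain of open links that all meet $U_j$. Condition on the long links. Each annulus not met by an open long link must be crossed by links that meet no other annulus. These events are independent, and by \eqref{eq-block} each has probability at most $1-\delta_1$. Therefore
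\[
\PP(B_n\lr\partial B_N)\le\E[(1-\delta_1)^{J-Y}]\le(1-\delta_1)^J\,\E[2^Y].
\]
By \eqref{eq-loops}, for $i<k$ the links that meet exactly $U_i,\dots,U_k$ have total intensity at most $CLR^{-(k-i)}$. By independence,
\[
\E[2^Y]\le\exp\Big(\sum_{0\le i<k<J}CL\,R^{-(k-i)}\,2^{k-i+1}\Big)\le e^{CLJ/R}.
\]
Choose $R$ so that the last bound is at most $e^{\delta_1J/2}$. Since $J\ge\log_R(N/n)-1$, we obtain \eqref{eq-power} with $\eta=\delta_1/(2\log R)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-lattice}]
By Theorem~\ref{thm-cont}, Theorem~\ref{thm-power} applies at $\alpha_c$. This gives the first bound. The second follows, because a cluster with $N$ vertices reaches distance $cN^{1/3}$. The loops that meet $B_N$ have weight at most $CN^3$. Coupling the two intensities, we get $\theta(\alpha\mu)\le CN^{-\eta}+C(\alpha-\alpha_c)N^3$ for every $N$, and it remains to optimize in $N$.
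\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-metric}]
For $q=2^j$, replace each metric graph loop, and each open Bernoulli edge, by the set of vertices of $\GG$ that it covers. Discard the sets with fewer than two vertices. This gives an intensity $\lambda_q$ of loop type with $D=1$ and $\alpha(\lambda_q)=\alpha$, which depends continuously on $(\alpha,p)$. Almost surely, any two intersecting loops share an interval. So as $j\to\infty$, the connections between lattice points for $\lambda_q$ increase to those on the metric graph.

If there is no unbounded cluster, then $\theta(\lambda_q)=0$ for all $q$. The constants in Theorem~\ref{thm-power} do not depend on $q$, so its bounds pass to the limit. If there is an unbounded cluster, then $\PP(B_m\lr\partial B_{Lm})>1-\delta_1$ for some $m$. The same inequality then holds for some $\lambda_q$. By Proposition~\ref{prop-ratio} and Theorem~\ref{thm-cont}, $\theta(\lambda_q)>0$ at $(\alpha,p)$ and at all nearby parameters.
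\end{proof}

\subsection{Proof of Lemma~\ref{lem-hit}}

Let $e_A$ be the equilibrium measure of $A$, whose total mass is $\capa(A)$. Since $\sum_aG(x,a)e_A(a)\le1$ for all $x$, the strong Markov property shows that for any stopping time $\tau$,
\begin{equation}\label{eq-visits}
P_z(X\text{ hits $A$ before }\tau)\ge\sum_{a\in A}e_A(a)\,E_z\big[\#\{n<\tau:X_n=a\}\big].
\end{equation}

To prove (a), partition $\ZZ^3$ into cubes of side $\lfloor t/8\rfloor$. Let $A'$ be the part of $A$ in one cube, and start the walk at a point $z$ of that cube. We impose three requirements in turn.

First, the walk hits $A'$ within $t^2/4$ steps and before leaving $B_{t/4}(z)$. By \eqref{eq-visits}, this has probability at least $c\capa(A')/t$.

Second, the next $n_0=\lfloor t^2/4\rfloor$ steps stay within distance $t/4$ of the hitting point and have a range of capacity at least $c_1t$. The confinement has probability at least $c$. The capacity of the range is at least $n_0^2/\sum_{1\le i,j\le n_0}G(X_i,X_j)$, and this sum has expectation at most $Ct^3$. By Markov's inequality, the second requirement has probability at least $c/2$ if $c_1$ is small.

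Third, for a given even $n\in[t^2,2t^2]$, the walk is at $z$ at time $n$ without having left $B_t(z)$. This has conditional probability at least $ct^{-3}$.

Multiply by $1/n$, and sum over $n$ and $z$. The loops of $\cL_t$ that are rooted in the cube and meet $A'$ have weight at least $c\capa(A')/t$. Summing over the cubes gives (a), because capacity is subadditive.

For (b), apply the Markov property at time $\lfloor t^2/2\rfloor$. The probability of then being at $v$ at a given time $n\in[t^2,2t^2]$ is at most $Ct^{-3}$, and the sum of $1/n$ over these $n$ is bounded. \qed

\subsection{Proof of Lemma~\ref{lem-thick}}

The idea is as follows. Suppose the cluster has capacity $x$ per unit length on smaller scales. Then on each of those scales it collects loops whose capacities add up to order $x$ per unit length. When $x$ is small, the contributions of different scales add, so a bounded number of scales doubles the capacity.

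For probability measures $\nu,\nu'$ on $\ZZ^3$, write $\cE(\nu,\nu')=\sum_{y,y'}G(y,y')\nu(y)\nu'(y')$. Recall that $\capa(A)\ge1/\cE(\nu,\nu)$ if $\nu$ is supported on $A$. If $\cC$ spans $I$, take one point of $\cC_I$ for each value of $\pi$. The uniform measure on these points shows that
\begin{equation}\label{eq-apriori}
\capa(\cC_I)\ge c|I|/\log(2|I|).
\end{equation}

Fix $\pi$, $O$, the system, and the interval $I_0$ in the statement. Let $\Psi(x)$ be the maximum, over intervals $I\subset I_0$, of the probability that $\cC$ spans $I$ and $\capa(\cC_I)\le x|I|$. We will find $J$ and $x_0>0$, depending only on $D$ and $\alpha_0$, such that
\begin{equation}\label{eq-rec}
\Psi(x)\le2J\,\Psi(x/2)+Je^{-1/x}\qquad\text{for all }x\le x_0 .
\end{equation}
By \eqref{eq-apriori}, $\Psi$ vanishes near zero. Iterating \eqref{eq-rec} therefore gives
\[
\Psi(x)\le\sum_{i\ge0}J(2J)^ie^{-2^i/x}\qquad\text{for }x\le x_0,
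\]
which proves the lemma.

To prove \eqref{eq-rec}, fix $I\subset I_0$ and put $s=|I|$. By \eqref{eq-apriori}, we may assume that $s\ge\frac12e^{c/x}$. We will choose a small constant $b\le1/24$, then $J$, and then $x_0\le1$. Put $\beta=bx$ and $u_j=\lfloor\beta^js\rfloor$ for $1\le j\le J+1$. Once $x_0$ is small, all the $u_j$ exceed $t_0$ and any other constant that we need.

\medskip\noindent\emph{Step 1: the cluster collects loops on each scale.} Fix $j\le J$, and put $t_j=u_{j+1}$. Then $1/(2\beta)\le u_j/t_j\le2/\beta$. Inside $I$, take $n_j=\lfloor s/u_j\rfloor\ge1/x$ consecutive intervals of length $u_j$, which we call \emph{$j$-intervals}. For a $j$-interval $I'$, let $I''$ be a middle part of length at least $u_j/3$, at distance at least $u_j/4$ from both ends. Call $I'$ \emph{thick} if $\capa(\cC_{I''})>\frac x2|I''|$. By Markov's inequality,
\begin{equation}\label{eq-half}
\PP(\cC\text{ spans }I,\text{ fewer than half of the $j$-intervals are thick})\le2\Psi(x/2).
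\end{equation}

Let $\cK(I')$ be the family of links that are contained in the layer of $I'$, have diameter at most $3t_j$, and have capacity at least $c_1t_j$. For distinct $j$-intervals these families are disjoint. Call $I'$ \emph{occupied} if $\cC$ meets an open link of $\cK(I')$.

We have $3t_j\le u_j/4$. So if a loop of $\cL_{t_j}$ meets $\cC_{I''}$, every link whose trace is its range belongs to $\cK(I')$. By Lemma~\ref{lem-hit}(a), a thick interval thus satisfies
\[
\lambda_{\cK(I')}(\cC)\ge c\,xu_j/t_j\ge c/b .
\]
Fix $b$ so that this is at least $8$. By Lemma~\ref{lem-avoid}, any given $k$ of the $j$-intervals are all thick and unoccupied with probability at most $e^{-8k}$. Hence the probability that at least $n_j/4$ of them are thick and unoccupied is at most $2^{n_j}e^{-2n_j}\le e^{-1/x}$.

Combine this with \eqref{eq-half} and take a union bound over $j$. Outside an event whose probability is at most the right side of \eqref{eq-rec}, if $\cC$ spans $I$, then for each $j\le J$ at least $n_j/4$ of the $j$-intervals are occupied. It remains to show that this forces $\capa(\cC_I)>xs$.

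\medskip\noindent\emph{Step 2: the capacities of different scales add.} In each occupied $j$-interval $I'$, choose an open link $S\in\cK(I')$ that meets $\cC$. Its trace lies in $\cC_I$. Let $\nu_S$ be the normalized equilibrium measure of the trace. Its potential is at most $1/\capa(S)\le1/(c_1t_j)$ everywhere, and so
\begin{equation}\label{eq-pot}
\sum_{y'}G(y,y')\nu_S(y')\le\frac{C}{t_j+\dist(\pi(y),\pi(S))}\qquad\text{for all }y\in\ZZ^3.
\end{equation}
Let $\nu_j$ be the average of the measures $\nu_S$ chosen on scale $j$. It gives mass at most $4/n_j\le Cu_j/s$ to the layer of each $j$-interval. In the next two displays $C$ does not depend on $J$.

Apply \eqref{eq-pot}, treating separately the $j$-interval that contains $\pi(y)$ and its two neighbors. This gives
\[
\cE(\nu_j,\nu_j)\le\frac{Cu_j}{s}\Big(\frac1{t_j}+\sum_{i=1}^{n_j}\frac1{iu_j}\Big)\le\frac Cs\Big(\frac1\beta+J\log\frac1\beta\Big).
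\]
Next let $k>j$, so that $u_k\le t_j$. Then $\nu_k$ gives mass at most $Ct_j/s$ to the layer of any interval of length $t_j$. For a link $S$ on scale $j$, the set $\pi(S)$ has diameter at most $3t_j$. So \eqref{eq-pot} gives
\[
\cE(\nu_j,\nu_k)\le\frac Cs\log\frac{s}{t_j}\le\frac Cs\,J\log\frac1\beta .
\]
Therefore the measure $\nu=J^{-1}\sum_j\nu_j$, which is supported on $\cC_I$, satisfies
\[
\cE(\nu,\nu)\le\frac Cs\Big(\frac1{Jbx}+J\log\frac1{bx}\Big).
\]
Choose $J$ so that $C/(Jb)\le1/4$. Then choose $x_0$ so that $CJ\log(1/(bx))\le1/(4x)$ for all $x\le x_0$. We obtain $\capa(\cC_I)\ge2xs$, which completes the proof of \eqref{eq-rec}. \qed

\subsection{Proof of Lemma~\ref{lem-seeds}}

For a facet $F$ of $B_N(v)$, let $\cC^F$ be the union of the clusters of the points of $F$, formed using only the links contained in $B_{2N}(v)$. Let $X$ be an independent random walk started at $v$, and put
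\[
\rho=\max_F\ \PP(X_n\notin\cC^F\text{ for all }n\le r^2/2).
\]
Consider a loop rooted at $v$ whose range $A$ is not an $(N,\delta)$-seed. Then $\PP(A\cap\cC^F=\emptyset)>\delta$ for some facet $F$. By Markov's inequality and Lemma~\ref{lem-hit}(b), the loops of $\cL_r$ with this property have total weight at most $C\delta^{-1}\rho\,r^{-3}$. So it suffices to make $\rho$ arbitrarily small, by taking $L$ large and $\delta_1$ small.

Fix $F$, $\kappa>0$ and an integer $J$. Put $s_j=8^jm$, and assume that $L\ge8^J$ and $N>D$. Take $\pi(y)=|y-v|$, and let $I_j$ be the set of integers in $(s_j,2s_j]$, for $0\le j<J$. By Lemma~\ref{lem-facet}, $\cC^F$ meets $B_m(v)$ except with probability $\delta_2=(C\delta_1)^{1/24}$. In that case it spans every $I_j$. By Lemma~\ref{lem-thick} and Markov's inequality, outside an event of probability $\delta_2+2f(\kappa)$ we have $\capa(\cC^F_{I_j})>\kappa s_j$ for at least $J/2$ values of $j$.

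For such a $j$, by \eqref{eq-visits}, a walk started anywhere in $B_{s_j}(v)$ hits $\cC^F_{I_j}$ before leaving $B_{4s_j}(v)$ with probability at least $c\kappa$. When it leaves $B_{4s_j}(v)$, it is in $B_{s_{j+1}}(v)$. By the strong Markov property, $X$ leaves $B_{s_J}(v)$ without hitting $\cC^F$ with probability at most $(1-c\kappa)^{J/2}$. The expected exit time from $B_{s_J}(v)$ is at most $Cs_J^2$. Hence
\[
\rho\le\delta_2+2f(\kappa)+(1-c\kappa)^{J/2}+C\,(8^JM/L)^2 .
\]
Choose $\kappa$ small, then $J$ large, and finally $L_0$ large and $\delta_1$ small. None of these choices depends on $m$. \qed

\end{document}
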